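# Every finite-index subgroup of SL(2,ℤ) is a Veech group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ellenberg and McReynolds proved that every finite-index subgroup of $\Gamma(2)$ containing $-1$ is the Veech group of an origami. We remove both restrictions: every finite-index subgroup of $\mathrm{SL}_2(\mathbb Z)$ is the Veech group of an origami, which can be taken to be normal. We also show that every extension of such a subgroup by a finite group is the full affine group of an origami. As an application, every curve over a number field $K$ is birational over $K$ to a smooth embedded Teichmüller curve. Finally, for an arbitrary translation surface we characterize the groups of affine maps that arise from its finite covers.

## 1. Introduction

A *translation surface* $X$ is a compact connected Riemann surface with a nonzero holomorphic 1-form. Let $\mathrm{Aff}(X)$ be its group of affine homeomorphisms, including the orientation-reversing ones. Let $D\colon \mathrm{Aff}(X)\to \mathrm{GL}_2(\mathbb R)$ be the derivative, and write $\mathrm{GL}(X)$ for its image. The *Veech group* is $\mathrm{SL}(X)=\mathrm{GL}(X)\cap \mathrm{SL}_2(\mathbb R)$. No points are marked. We write $\mathrm{Aff}(X,\Sigma)$ for the subgroup preserving a finite set $\Sigma$.

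All covers of surfaces are finite and connected. An *origami* is a cover of $E=\mathbb C/\mathbb Z[i]$ unbranched outside $0$, equipped with the pullback of $dz$. It is *normal* if the cover is Galois.

### Previous results

The problem is to decide which finite-index subgroups of $\mathrm{SL}_2(\mathbb Z)$ are Veech groups. Schmithüsen [S2] realized many classical congruence subgroups, and Herrlich [He] constructed normal origamis with Veech group $\mathrm{SL}_2(\mathbb Z)$. The strongest general result I know is the following.

> **Theorem** (Ellenberg–McReynolds [EM]). Every finite-index subgroup of $\Gamma(2)$ containing $\{\pm1\}$ is the Veech group of an origami. Consequently every curve over $\overline{\mathbb Q}$ is birational over $\mathbb C$ to a Teichmüller curve.

Schlage-Puchta and Weitze-Schmithüsen [SW] record the general problem as open. Chen's 2025 survey [C3] states the theorem above, and obtains an arbitrary modular curve as a *quotient* of a moduli space of covers of elliptic curves.

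There are three related results.

- Hidalgo [Hi] realized every finite group as the deck group of an origami.
- Möller [Mö] showed that $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts faithfully on the set of origami curves.
- Finster [Fi] treated primitive surfaces $Y$ satisfying a condition she calls $(\star)$. She realized the stabilizers of partitions of $H_1(Y,\mathbb Z/n)$ as Veech groups of covers of $Y$.

### New results

**Theorem A.** *Every finite-index subgroup $\Gamma$ of $\mathrm{GL}_2(\mathbb Z)=\mathrm{Out}(F_2)$ is the stabilizer of a finite-index normal subgroup of $F_2$, and equals $\mathrm{GL}(X)$ for a normal origami $X$. In particular, every finite-index subgroup of $\mathrm{SL}_2(\mathbb Z)$ is the Veech group of a normal origami.*

If we give up normality, we can prescribe the whole affine group.

**Theorem B.** *Let $\delta\colon\mathcal A\to \mathrm{GL}_2(\mathbb Z)$ be any group homomorphism with finite kernel and finite-index image. Then there are an origami $X$ and an isomorphism $\mathrm{Aff}(X)\cong\mathcal A$ that carries $D$ to $\delta$.*

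These theorems complete the classification in the arithmetic case. By Gutkin–Judge [GJ], a surface whose Veech group is commensurable with a conjugate of $\mathrm{SL}_2(\mathbb Z)$ is a linear image of an origami. Its periods then form a lattice, which $\mathrm{GL}(X)$ preserves. So the arithmetic Veech groups are exactly the conjugates of the finite-index subgroups of $\mathrm{SL}_2(\mathbb Z)$. In genus at least two $\ker D$ is finite, so Theorem B lists all affine groups of such surfaces.

Let $\mathsf M_g$ be the coarse moduli space of genus $g$ curves and $\mathcal M_{1,1}$ the moduli stack of elliptic curves, both over $\mathbb Q$. By a *Teichmüller curve* we mean a closed algebraic curve in $\mathsf M_g(\mathbb C)$ that is the image of a Teichmüller disc. We do not pass to its normalization.

**Theorem C.**

1. *Let $Z$ be the coarse space of a connected finite étale cover of $\mathcal M_{1,1}$. For some $g\ge2$ there is a closed immersion of $\mathbb Q$-schemes $Z\hookrightarrow\mathsf M_g$ that maps every component of $Z_{\mathbb C}$ onto a Teichmüller curve.*
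2. *Let $C$ be a smooth projective geometrically connected curve over a number field $K\subset \mathbb C$. Some dense open subset of $C$ is isomorphic over $K$ to a Teichmüller curve whose field of definition in $\mathsf M_g$ is exactly $K$.*

The last theorem applies to all translation surfaces.

**Theorem D.** *Let $Y$ be a translation surface, let $\Sigma$ be a nonempty finite set containing the zeros of its 1-form, and put $\pi=\pi_1(Y\setminus\Sigma)$. Consider covers of $Y$ unbranched outside $\Sigma$. For a subgroup $\mathcal A\le \mathrm{Aff}(Y,\Sigma)$ the following are equivalent.*

1. *$\mathcal A$ contains the kernel of $\mathrm{Aff}(Y,\Sigma)\to\mathrm{Out}(\pi/\pi')$ for some finite-index characteristic subgroup $\pi'\le\pi$.*
2. *For some cover $X\to Y$, $\mathcal A$ is the group of all elements that lift to $X$.*
3. *For some Galois cover $X\to Y$, every affine map of $X$ descends to $Y$, and the image of $\mathrm{Aff}(X)$ is $\mathcal A$.*
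4. *For some cover $X\to Y$, every affine map of $X$ descends to $Y$, and descent is an isomorphism $\mathrm{Aff}(X)\to\mathcal A$.*

Condition (1) holds for every subgroup containing the kernel of the action on $H_1(Y,\mathbb Z/n)$. This removes both $(\star)$ and the partition hypothesis from Finster's theorem. It also follows that all congruence subgroups of the odd Hecke groups are Veech groups (Corollary 6). I do not decide whether (1) holds for every finite-index subgroup when $Y$ is not arithmetic.

### Method

As in [EM], the starting point is the congruence subgroup property.

> **Asada's theorem** ([As]; see [BER] for this formulation). Every finite-index subgroup of $\mathrm{Aut}(F_2)$ contains the kernel of $\mathrm{Aut}(F_2)\to\mathrm{Aut}(F_2/N)$ for some finite-index characteristic subgroup $N\le F_2$.

This shows that $\Gamma$ *contains* the kernel of an action on a finite quotient. To make $\Gamma$ *equal* to a stabilizer, we find a section of the free group on which automorphisms permute independent lines as in a regular representation (§2). The idea of finding such modules in free Lie algebras is due to Bryant and Kovács [BK], who used it for automorphisms of $p$-groups. A Frattini argument then removes unwanted translations (§3). Theorem B also uses the device of filling in one puncture of a four-punctured sphere, as in [DDH], [As] and [EM].

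## 2. Congruence subgroups are stabilizers

For a vector space $V$, let $\mathrm{Lie}_k(V)\subset V^{\otimes k}$ be the span of the brackets $[v_1,\dots,v_k]=[[v_1,\dots,v_{k-1}],v_k]$ in the tensor algebra. The first lemma is a form of the Bryant–Kovács theorem. We give a direct proof.

**Lemma 1.** *Let $V$ be an $\mathbb F_p$-vector space of finite dimension $d\ge2$. There are $k\geq 2$ and $0\ne w\in\mathrm{Lie}_k(V)$ such that the lines $g\cdot\mathbb F_pw$, indexed by $g\in\mathrm{PGL}(V)$, are linearly independent.*

*Proof.* Choose a prime $r>|\mathrm{GL}(V)|$, so that $r>d$. Put $\mathbb K=\mathbb F_{p^r}$ and choose an injective $\mathbb F_p$-linear map $\alpha\colon V\to\mathbb K$. We extend linear maps $V\to\mathbb K$ to ring homomorphisms $\mathrm{Sym}(V)\to\mathbb K$.

*Claim. For each nonscalar $g\in\mathrm{GL}(V)$ there is a homogeneous $f_g\in\mathrm{Sym}(V)$ with $\alpha(f_g)\neq0$ and $\alpha(gf_g)=0$.*

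Suppose this fails for $g$. Fix $0\ne x\in V$ and define linear maps
$$\alpha'(v)=\alpha(v)/\alpha(x),\qquad \beta'(v)=\alpha(gv)/\alpha(gx).$$
Both send $x$ to $1$. Homogenizing with powers of $x$, our supposition gives $\ker\beta'\subset\ker\alpha'$ in $\mathrm{Sym}(V)$. Both ring homomorphisms are onto, since their images are subfields larger than $\mathbb F_p$ and $r$ is prime. Hence $\alpha'=\sigma\beta'$ for some $\sigma\in\mathrm{Gal}(\mathbb K/\mathbb F_p)$. On $V$ this says
$$\sigma\circ\alpha\circ g=c\,\alpha\qquad\text{for some }c\in\mathbb K^\times .$$

Let $n<r$ be the order of $g$. Iterating shows that $\sigma^n\circ\alpha$ is proportional to $\alpha$. So $\sigma^n$ fixes $\alpha'(V)$ pointwise, and $\sigma^n=1$. The Galois group has prime order $r$, so $\sigma=1$.

Now $c$ is a root of the characteristic polynomial of $g$, which has degree $d<r$. Thus $c\in\mathbb F_p$. Since $\alpha$ is injective, $g$ is the scalar $c$. This contradiction proves the claim.

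Let $f$ be the product of all the $f_g$. Then $\alpha(f)\ne0$, while $\alpha(gf)=0$ for every nonscalar $g$. Write $f=\sum_j u_{j1}\cdots u_{jm}$ with $u_{ji}\in V$. Choose independent $x,y\in V$ and a linear map $\eta\colon V\to\mathbb K$ with $\eta(x)=1$ and $\eta(y)=0$. Put $k=m+2$ and
$$w=\sum_j[x,y,u_{j1},\dots,u_{jm}].$$

Let $\phi$ be the homomorphism from the tensor algebra to $2\times2$ matrices over $\mathbb K$ given by
$$\phi(v)=\begin{pmatrix}0&\eta(v)\\0&\alpha(v)\end{pmatrix}\qquad(v\in V).$$
With $e_{12}$ the matrix unit, we have
$$[\phi(v),\phi(v')]=\big(\eta(v)\alpha(v')-\eta(v')\alpha(v)\big)e_{12},\qquad [e_{12},\phi(u)]=\alpha(u)e_{12}.$$
Therefore
$$\phi(gw)=\big(\eta(gx)\alpha(gy)-\eta(gy)\alpha(gx)\big)\,\alpha(gf)\,e_{12}.$$
This is nonzero for $g=1$ and zero for nonscalar $g$. If $g_1,g_2,\dots$ represent the elements of $\mathrm{PGL}(V)$, then $\phi\circ g_i^{-1}$ kills $g_jw$ exactly when $j\neq i$. So the $g_jw$ are linearly independent. ∎

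Let $F$ be a free group of finite rank at least $2$, with profinite completion $\widehat F$. We identify finite-index subgroups of $F$ with open subgroups of $\widehat F$. Call such a subgroup *invariant* if every continuous automorphism of $\widehat F$ preserves it. Every open subgroup contains an invariant one, namely the intersection of all open subgroups of the same index.

**Proposition 2.** *Let $N\le\widehat F$ be invariant, and let $p$ be a prime not dividing $[\widehat F:N]$. Put $V=H_1(N,\mathbb F_p)$ and $P=\mathrm{PGL}(V)$, and let $\rho\colon\mathrm{Aut}(\widehat F)\to P$ be the natural homomorphism.*

*(a) The group $\widehat F/N$ acts faithfully on $V$, and $\ker\rho$ acts trivially on $\widehat F/N$.*

*(b) There are invariant subgroups $N^-\le N^+\le\ker(N\to V)$ such that $N/N^-$ is a $p$-group and $W=N^+/N^-$ is a central elementary abelian subgroup of it. Moreover, $W$ is a direct sum of lines*
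$$W=\bigoplus_{g\in P}\ell_g,\qquad\text{with } a\,\ell_g=\ell_{\rho(a)g}\ \text{ for all }a\in\mathrm{Aut}(\widehat F).$$

*Proof.* (a) Let $N'/N$ be the kernel of the action on $V$. Its order is prime to $p$, so $H_1(N',\mathbb F_p)$ is the space of coinvariants $V_{N'/N}=V$. Thus $N'$ and $N$ have the same rank, and Schreier's formula gives $N'=N$.

If $a$ acts on $V$ as a scalar and $x\in\widehat F$, then conjugation by $a(x)$ and conjugation by $x$ act identically on $V$. Hence $a(x)\equiv x\pmod N$.

(b) Take $k$ and $w$ from Lemma 1. Let $I$ be the augmentation ideal of the completed group algebra $\mathbb F_p[[N]]$, and let $I^j$ denote its closed powers. Since $N$ is free, the Magnus expansion shows that $x\mapsto x-1$ induces isomorphisms $V^{\otimes j}\cong I^j/I^{j+1}$. These are equivariant for all automorphisms of $N$.

The subgroups $N_{(j)}=N\cap(1+I^j)$ are invariant, and $N/N_{(k+1)}$ embeds in the finite $p$-group $1+I/I^{k+1}$. The map $x\mapsto x-1$ embeds $N_{(k)}/N_{(k+1)}$ equivariantly in $V^{\otimes k}$. The identity
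$$xyx^{-1}y^{-1}-1=[x-1,\,y-1]\,x^{-1}y^{-1}$$
shows that $N_{(k)}/N_{(k+1)}$ is central in $N/N_{(k+1)}$. It also shows that iterated group commutators map to the corresponding Lie brackets. So the image in $V^{\otimes k}$ contains $\mathrm{Lie}_k(V)$.

Put $\ell_g=g\cdot\mathbb F_pw$ and $N^-=N_{(k+1)}$. Let $N^+\le N_{(k)}$ be the preimage of $\bigoplus_{g\in P}\ell_g$. It maps to zero in $V$ because $k\ge2$. ∎

Suppose a group $A$ acts on $\widehat F$ by automorphisms. Call $B\le A$ a *congruence subgroup* if it contains the kernel of the action on $\widehat F/N$ for some invariant $N$. Any smaller invariant subgroup then works as well.

**Corollary 3.** *Every congruence subgroup $B\le A$ is the stabilizer in $A$ of an open subgroup $M\le\widehat F$. One can choose $M$ inside any given open subgroup.*

*Proof.* Choose $N$ as in the definition and inside the given subgroup. Apply Proposition 2, regarding $\rho$ as a homomorphism on $A$. Put $Q=\rho(B)$. By (a) we have $\ker\rho\le B$, so $B=\rho^{-1}(Q)$. Define $M$ by
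$$M/N^-=\bigoplus_{g\in Q}\ell_g. \tag{2.1}$$
By (b), an element $a$ stabilizes $M$ if and only if $\rho(a)Q=Q$, that is, if and only if $a\in B$. ∎

## 3. Covers with prescribed affine group

Let $(Y,\Sigma)$ be as in Theorem D. Let $\widetilde Y$ be the universal cover of $Y\setminus\Sigma$, with its translation structure and deck group $\pi$. From now on, $A$ is the group of all affine homeomorphisms of $\widetilde Y$, and
$$F=\ker\big(D\colon A\to \mathrm{GL}_2(\mathbb R)\big).$$
The group $A$ acts on $F$ by conjugation. We write $\mathrm{Nor}$ for normalizers. The following description is standard; for origamis it is due to Schmithüsen [S1].

**Lemma 4.** *The group $F$ is free of finite rank at least $2$, and contains $\pi$ with finite index. If $(Y,\Sigma)=(E,\{0\})$, then $F=\pi\cong F_2$, conjugation identifies $A$ with $\mathrm{Aut}(F_2)$, and $D$ identifies $A/F$ with $\mathrm{GL}_2(\mathbb Z)$.*

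*Proof.* Identify $\widetilde Y$ conformally with the upper half-plane $\mathbb H$, so that $\pi$ is a nonuniform lattice in $\mathrm{PSL}_2(\mathbb R)$. Then $F$ is the stabilizer of the lifted 1-form, a closed subgroup containing $\pi$. It acts freely, because a translation with a fixed point is the identity.

The Lie algebra of $F$ is therefore a proper subalgebra of $\mathfrak{sl}_2(\mathbb R)$. It is normalized by the Zariski dense group $\pi$, so it is zero. Thus $F$ is a torsion-free nonuniform lattice containing $\pi$. This proves the first assertion.

For the torus, $\chi(\pi)=-1$ forces $F=\pi$. Hence $A/F=\mathrm{Aff}(E,\{0\})=\mathrm{GL}_2(\mathbb Z)$. By Nielsen's theorem this group maps isomorphically to $\mathrm{Out}(F_2)$, and so $A\cong\mathrm{Aut}(F_2)$. ∎

For a finite-index subgroup $H\le\pi$, let $X_H\to Y$ be the cover obtained by filling in the punctures of $\widetilde Y/H$. Call $H$ *ramified* if every point of $X_H$ above $\Sigma$ is a ramification point. Equivalently, $H$ contains no element of $\pi$ represented by a simple loop around a puncture. Finite-index subgroups of ramified subgroups are ramified.

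If $H$ is ramified, the points above $\Sigma$ are exactly the zeros of the 1-form on $X_H$. Affine maps of $X_H$ are then the same as affine maps of $\widetilde Y/H$, so
$$\mathrm{Aff}(X_H)=\mathrm{Nor}_A(H)/H. \tag{3.1}$$
Similarly, $\mathrm{Aff}(Y,\Sigma)=\mathrm{Nor}_A(\pi)/\pi$.

**Proposition 5.** *Let $B\le A$ be a congruence subgroup. Let $H_0$ be a finite-index subgroup of $\pi$ that is also a normal subgroup of $B$. Then there are ramified finite-index subgroups $M\le H\le H_0$ such that:*

*(a) $\mathrm{Nor}_A(M)=B$;*

*(b) $\mathrm{Nor}_A(H)\le B$, and the natural map $\mathrm{Nor}_A(H)/H\to B/H_0$ is an isomorphism.*

*Proof.* Choose an invariant $N\le H_0$ so small that $B$ contains the kernel of the action on $F/N$ and $H_0/N$ maps onto $(\mathbb Z/3)^2$. We use the notation of Proposition 2. Put $Q=\rho(B)$ and define $M$ by (2.1). The proof of Corollary 3 gives $B=\rho^{-1}(Q)$ and (a).

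Let bars denote images in $B/M$. The group $\overline N$ is a normal Sylow $p$-subgroup of the finite group $\overline H_0$. By the Schur–Zassenhaus theorem it has a complement $R$, and all complements are conjugate in $\overline H_0$. Define $H\ge M$ by
$$\overline H=\mathrm{Nor}_{\overline H_0}(R).$$
An element of $\overline N$ that normalizes $R$ centralizes it, since its commutators with $R$ lie in $\overline N\cap R=1$. Hence
$$\overline H=R\times C_{\overline N}(R),\qquad \overline H\cap\overline N=C_{\overline N}(R). \tag{3.2}$$

*Step 1: $\mathrm{Nor}_A(H)\le B$.* Put $U=M/N^-$ and $U'=(H\cap N^+)/N^-$, so that $U\subset U'\subset W$. The group $N$ acts trivially on $W$, and $\overline H_0=\overline NR$. So (3.2) gives
$$U'=\{u\in W: hu-u\in U\text{ for all }h\in H_0\}.$$
The noncyclic group $H_0/N$ acts faithfully on $V$, so it does not act by scalars. Fix $h\in H_0$ with $\rho(h)\neq1$.

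Let $g\notin Q$ and $0\ne u\in\ell_g$. Since $hu\in\ell_{\rho(h)g}$, the vector $hu-u$ has nonzero $\ell_g$-component. It is therefore not in $U$, and $u\notin U'$. Thus
$$\ell_g\subset U'\iff g\in Q .$$
Any $a\in\mathrm{Nor}_A(H)$ preserves $U'$. So $\ell_{\rho(a)}=a\ell_1\subset U'$, which gives $\rho(a)\in Q$ and $a\in B$.

*Step 2: the isomorphism in (b).* By (3.2), $R$ is the set of elements of $\overline H$ of order prime to $p$. So an element of $\overline B$ that normalizes $\overline H$ normalizes $R$. The converse holds by the definition of $\overline H$, since $\overline H_0$ is normal in $\overline B$. With Step 1 this gives
$$\mathrm{Nor}_A(H)/M=\mathrm{Nor}_{\overline B}(R).$$
This group meets $\overline H_0$ in $\overline H$, which proves injectivity.

For $b\in\overline B$, the group $bRb^{-1}$ is another complement to $\overline N$ in $\overline H_0$. It is therefore $\overline H_0$-conjugate to $R$. Hence $\overline B=\overline H_0\,\mathrm{Nor}_{\overline B}(R)$, which proves surjectivity.

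*Step 3: $H$, and hence $M$, is ramified.* Suppose that $c\in H$ is represented by a simple loop around a puncture of $Y\setminus\Sigma$, which we may take to be positively oriented. The least positive power $c^e$ lying in $N$ represents a simple loop around a puncture $s$ of $\widetilde Y/N$. Let
$$v_s\in V=H_1(\widetilde Y/N,\mathbb F_p)$$
be its class. By (3.2), the image of $c^e$ in $\overline N$ centralizes $R$. Since $M$ maps to zero in $V$, the class $v_s$ is fixed by $H_0/N$.

The deck group $H_0/N$ permutes the punctures of $\widetilde Y/N$ with cyclic stabilizers. It maps onto $(\mathbb Z/3)^2$, so the orbit of $s$ has at least three elements. All punctures in this orbit have the same class, since $v_{hs}=hv_s=v_s$. But the only linear relation among the puncture classes of a surface is that their sum is zero. When there are at least three punctures, distinct punctures therefore have distinct classes. This is a contradiction. ∎

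**Proof of Theorem A.** Take $(Y,\Sigma)=(E,\{0\})$ and $B=D^{-1}(\Gamma)$. By Lemma 4 and Asada's theorem, $B$ is a congruence subgroup. Proposition 5 with $H_0=F$ gives a ramified $M$ with $\mathrm{Nor}_A(M)=B$. Since $F\le B$, the subgroup $M$ is normal in $F$, and its stabilizer in $\mathrm{Out}(F_2)$ is $\Gamma$. By (3.1), $\mathrm{GL}(X_M)=D(B)=\Gamma$. ∎

**Proof of Theorem D.** Each of (3) and (4) implies (2).

Assume (2), with $X=X_H$. Choose a finite-index characteristic subgroup $\pi'$ of $\pi$ inside $H$. An affine map that is trivial in $\mathrm{Out}(\pi/\pi')$ preserves the conjugacy class of $H$, and so lifts to $X$. This gives (1).

Assume (1), and let $B\le\mathrm{Nor}_A(\pi)$ be the preimage of $\mathcal A$. Choose an invariant subgroup $N$ of $F$ inside $\pi'$. An element of $A$ acting trivially on $F/N$ normalizes $\pi$ and acts trivially on $\pi/\pi'$, so it lies in $B$. Thus $B$ is a congruence subgroup. Apply Proposition 5 with $H_0=\pi$. By (3.1), $X_M$ satisfies (3) and $X_H$ satisfies (4). ∎

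**Corollary 6.** *Let $Y$ have genus at least two, and suppose $\mathrm{SL}(Y)\le\mathrm{SL}_2(\mathcal O)$ for a subring $\mathcal O\subset\mathbb R$. Let $\Gamma\le\mathrm{SL}(Y)$ contain all elements of $\mathrm{SL}(Y)$ congruent to $1$ modulo $n\mathcal O$, for some integer $n\geq1$. Then $\Gamma$ is the Veech group of a cover of $Y$.*

*Proof.* We may assume $n\ge3$. Let $\Sigma$ be the set of zeros. The group of periods $\mathrm{Per}\subset\mathbb R^2$ is a torsion-free quotient of $H_1(Y,\mathbb Z)$ that spans $\mathbb R^2$. So the ring $\mathcal R$ of matrices generated by $\mathrm{SL}(Y)$ embeds in $\mathrm{End}_{\mathbb Z}(\mathrm{Per})$. Let $t$ be the order of the torsion subgroup of $\mathrm{End}_{\mathbb Z}(\mathrm{Per})/\mathcal R$.

Suppose an affine map $f$ acts trivially on $H_1(Y,\mathbb Z/nt)$. It preserves the intersection form modulo $nt\ge3$, so it preserves orientation. Moreover
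$$Df-1\in\mathcal R\cap nt\,\mathrm{End}_{\mathbb Z}(\mathrm{Per})\subset n\mathcal R .$$
Hence $Df\in\Gamma$. So $D^{-1}(\Gamma)$ satisfies condition (1) of Theorem D. ∎

This applies to the Hecke groups in $\mathrm{SL}_2(\mathbb Z[2\cos(\pi/q)])$ with $q\ge5$ odd, which are Veech groups by [Ve].

## 4. Proof of Theorem B

Here $(Y,\Sigma)=(E,\{0\})$, so $A=\mathrm{Aut}(F_2)$. To apply Proposition 5, we must express $\mathcal A$ as a quotient of a finite-index subgroup of $A$, compatibly with $D$. Put
$$L=\mathrm{PGL}_2(\mathbb Z),\qquad \Phi=\Gamma(2)/\{\pm1\},\qquad \Theta=L/\Phi .$$
Reduction modulo $2$ and the determinant identify $\Theta$ with $\mathrm{GL}_2(\mathbb F_2)\times\{\pm1\}$.

**Lemma 7.** *There are a finite-index subgroup $A_1\le A$ with $D(A_1)=\mathrm{GL}_2(\mathbb Z)$ and a homomorphism $\psi\colon A_1\to L$ with $\psi(A_1\cap F)=\Phi$.*

*Proof.* Write
$$T=(\mathbb R^2\setminus\mathbb Z^2)/2\mathbb Z^2=\widetilde Y/F_1,$$
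where $[F:F_1]=4$. The group $\mathrm{GL}_2(\mathbb Z)$ acts linearly on $T$. Let $A_1$ consist of all lifts of these maps to $\widetilde Y$. Then $D(A_1)=\mathrm{GL}_2(\mathbb Z)$ and $A_1\cap F=F_1$.

The surface $T/\{\pm1\}$ is a sphere with four punctures, and $\mathrm{GL}_2(\mathbb Z)$ fixes the puncture coming from $0$. Fill it in to obtain a thrice-punctured sphere $S$. The natural map $q\colon T\to S$ is $\mathrm{GL}_2(\mathbb Z)$-equivariant. It is also onto on fundamental groups. Indeed, $\pi_1(T)$ has index two in $\pi_1(T/\{\pm1\})$, and the other coset contains the loop around the filled puncture.

Identify $S$ with $\mathbb H/\Phi$, and lift $q$ to $\tilde q\colon\widetilde Y\to\mathbb H$. For $a\in A_1$, the homeomorphism of $S$ induced by $Da$ has a unique lift $\tilde a$ to $\mathbb H$ satisfying $\tilde q\circ a=\tilde a\circ\tilde q$. The map $a\mapsto\tilde a$ is a homomorphism. Its restriction to $F_1$ is the surjection $q_*\colon F_1\to\Phi$.

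A homeomorphism of $S$ is determined up to isotopy by its effect on the punctures and on the orientation. The action of $\Theta$ on $\mathbb H/\Phi$ realizes all twelve possibilities, with matrices of determinant $-1$ acting antiholomorphically. Thus conjugation by $\tilde a$ on $\Phi$ agrees with conjugation by some $\psi(a)\in L$. This element is unique because $\Phi$ has trivial centralizer in $L$. So $\psi$ is a homomorphism extending $q_*$. ∎

In particular, $\psi$ induces a homomorphism $\epsilon\colon\mathrm{GL}_2(\mathbb Z)\to\Theta$ with $\epsilon(Da)=\psi(a)\Phi$.

**Lemma 8.** *Let $J$ be a finite group and $\lambda\colon J\to\Theta$ a homomorphism. There are a finite-index subgroup $L'\le L$ and a surjection $\theta\colon L'\to J$ with $\lambda\theta(l)=l\Phi$ for all $l\in L'$.*

*Proof.* For $m\ge1$, let $L_m\le L$ consist of the classes of matrices that are scalar modulo $5^m$. A nontrivial torsion element of $L$ has $(\det,\mathrm{tr})$ equal to $(1,0)$, $(1,\pm1)$ or $(-1,0)$. None of these satisfies $\mathrm{tr}^2\equiv4\det\pmod5$. So $L_m$ is torsion-free. It is the fundamental group of the noncompact surface $\mathbb H/L_m$, and hence is free.

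The group $L_m$ maps onto $\Theta$. This is because $-1$ is a square modulo $5^m$, and every matrix over $\mathbb Z/(2\cdot5^m)$ of determinant $\pm1$ lifts to $\mathrm{GL}_2(\mathbb Z)$.

Let $L'$ be the preimage of $\lambda(J)$ in $L_m$. Its index in $L_1$ tends to infinity with $m$, so for large $m$ it is free of rank at least $|J|$. At least $|\ker\lambda|$ elements of a basis of $L'$ then have the same image $t\in\lambda(J)$.

Define $\theta$ by mapping these basis elements onto the set $\lambda^{-1}(t)$, and each other basis element to any lift of its image in $\lambda(J)$. The image of $\theta$ contains a coset of $\ker\lambda$, hence contains $\ker\lambda$, and maps onto $\lambda(J)$. So it is $J$. ∎

**Proof of Theorem B.** The group $\delta(\mathcal A)\cap\ker\epsilon$ has finite index in $\mathrm{GL}_2(\mathbb Z)$, so it contains a free subgroup of finite index. Lift this free group isomorphically to $\mathcal A$. The lift has finite index because $\ker\delta$ is finite. Let $\mathcal N$ be its normal core and put $J=\mathcal A/\mathcal N$.

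Then $J$ is finite, and $\epsilon\delta$ induces a homomorphism $\lambda\colon J\to\Theta$. The homomorphism
$$\iota\colon\mathcal A\to\mathrm{GL}_2(\mathbb Z)\times J,\qquad \iota(x)=(\delta(x),x\mathcal N),$$
is injective and has finite-index image. Take $L'$ and $\theta$ from Lemma 8, and define
$$\kappa\colon\psi^{-1}(L')\to\mathrm{GL}_2(\mathbb Z)\times J,\qquad \kappa(a)=(Da,\theta\psi(a)).$$

We claim that the image of $\kappa$ contains $\iota(\mathcal A)$. Given $x\in\mathcal A$, choose $l\in L'$ with $\theta(l)=x\mathcal N$ and $a\in A_1$ with $Da=\delta(x)$. Both $l$ and $\psi(a)$ map to $\epsilon\delta(x)$ in $\Theta$. By Lemma 7 we can multiply $a$ by an element of $A_1\cap F$ to arrange $\psi(a)=l$. Then $\kappa(a)=\iota(x)$, as claimed.

Put $B=\kappa^{-1}(\iota(\mathcal A))$ and $H_0=\ker\kappa$. Then $B$ has finite index in $A$, and $H_0$ is a finite-index subgroup of $F$ that is normal in $B$. The map $\iota^{-1}\kappa$ induces an isomorphism $B/H_0\cong\mathcal A$ carrying $D$ to $\delta$.

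By Asada's theorem, $B$ is a congruence subgroup. Proposition 5(b) and (3.1) now give an origami $X_H$ with
$$\mathrm{Aff}(X_H)=\mathrm{Nor}_A(H)/H\cong B/H_0\cong\mathcal A,$$
compatibly with derivatives. ∎

## 5. Proof of Theorem C

We keep $F=F_2$ and use the following standard facts about moduli of covers; see [C1] and [C2, §2].

The étale fundamental group $\Pi$ of $\mathcal M_{1,1}$, based at $E$, fits into an exact sequence
$$1\to\Delta\to\Pi\to\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)\to1,\qquad \Delta=\widehat{\mathrm{SL}_2(\mathbb Z)}.$$
The universal punctured elliptic curve gives a continuous homomorphism $\mu\colon\Pi\to\mathrm{Out}(\widehat F)$, extending the usual outer action of $\mathrm{SL}_2(\mathbb Z)$.

For a finite group $G$, the open normal subgroups of $\widehat F$ with quotient isomorphic to $G$ form a finite $\Pi$-set. Let $\mathcal H_G\to\mathcal M_{1,1}$ be the corresponding finite étale cover. In Chen's notation it is $\mathcal M(G)/\mathrm{Out}(G)$. Its complex points classify Galois covers $X\to E'$ of elliptic curves, unbranched outside the origin, whose deck group is isomorphic to $G$.

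These covers exist in families étale-locally on $\mathcal H_G$. On each connected component, the ramification index $e$ over the origin and the genus $g$ of $X$ are constant. The rule $(X\to E')\mapsto[X]$ defines a $\mathbb Q$-morphism from the coarse space of that component to $\mathsf M_g$.

We also need Belyi's theorem [Be] in the following form.

**Lemma 9.** *Let $C/K$ be as in Theorem C. Some dense open subset $C^\circ\subset C$, regarded as a $\mathbb Q$-scheme, is the coarse space of a connected finite étale cover of $\mathcal M_{1,1}$.*

*Proof.* Belyi's construction composes any nonconstant function in $K(C)$ with rational functions over $\mathbb Q$. It produces a map $C\to\mathbb P^1_K$ unbranched outside $\{0,1,\infty\}$. Removing these three fibres gives a finite étale map
$$C^\circ\to\mathbb P^1_{\mathbb Q}\setminus\{0,1,\infty\}.$$
The target is the coarse space of the stack of elliptic curves with full level two structure, and this stack is finite étale over $\mathcal M_{1,1}$. Pull $C^\circ$ back to it. Coarse spaces commute with flat base change, so the pullback has coarse space $C^\circ$. ∎

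The next lemma is a known consequence of the theorems of Asada and Belyi.

**Lemma 10.** *The homomorphism $\mu$ is injective.*

*Proof.* By Theorem A, every open subgroup of $\Delta$ is the stabilizer of an open normal subgroup of $\widehat F$. Hence $\ker\mu\cap\Delta=1$. Both groups are normal in $\Pi$, so $\ker\mu$ centralizes $\Delta$.

Let $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ be the image of an element of $\ker\mu$. Then $\sigma$ fixes the isomorphism class of every connected finite étale cover of $(\mathcal M_{1,1})_{\overline{\mathbb Q}}$. By Lemma 9 it fixes the isomorphism class of every smooth projective curve over $\overline{\mathbb Q}$. Considering $j$-invariants of genus one curves gives $\sigma=1$. Thus $\ker\mu\le\Delta$, and so $\ker\mu=1$. ∎

**Lemma 11.** *Let $Z$ be the coarse space of a connected component of $\mathcal H_G$ on which $e\ge42$. Then $Z\to\mathsf M_g$ is a closed immersion, and it maps each component of $Z_{\mathbb C}$ onto a Teichmüller curve.*

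*Proof.* Put $d=|G|$. By Riemann–Hurwitz, $2g-2=d(1-1/e)$, so $g\geq2$.

*Step 1: the curve determines the cover.* Let $f_i\colon X\to E_i$, for $i=1,2$, be Galois covers of elliptic curves, each of degree $d$ and branched only over the origin, with index $e$. Let $G_1$ and $G_2$ be their deck groups. Hurwitz's bound gives
$$|\mathrm{Aut}(X)|\le42(2g-2)<42d.$$
So each $G_i$ has index less than $e$ in $\mathrm{Aut}(X)$.

If $x\in f_1^{-1}(0)$, its stabilizer in $G_1$ has order $e$, and therefore meets $G_2$ nontrivially. Hence $x\in f_2^{-1}(0)$. By symmetry the two fibres are the same set $\Xi$.

The forms $f_1^*dz$ and $f_2^*dz$ both have divisor $(e-1)\Xi$, so they are proportional. The group of automorphisms preserving them contains $G_1$ and $G_2$. It acts freely on $X\setminus\Xi$, which has Euler characteristic $-d$, so its order divides $d$. Thus $G_1=G_2$, and the two covers define the same point of moduli. In particular, $Z(\mathbb C)\to\mathsf M_g(\mathbb C)$ is injective.

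*Step 2: the image is closed and smooth.* Each component of $Z_{\mathbb C}$ contains a normal origami. Regard its deck group as a subgroup of the mapping class group $\mathrm{Mod}_g$. The fixed locus of this subgroup in the Teichmüller space $\mathcal T_g$ is the Teichmüller space of the quotient torus with one marked point. This locus is the Teichmüller disc of the origami, and its image in $\mathsf M_g(\mathbb C)$ is the image of the component.

Let $\mathcal C$ be the set of all $\mathrm{Mod}_g$-conjugates of these deck groups. The preimage in $\mathcal T_g$ of the image of $Z(\mathbb C)$ is
$$\mathcal D=\bigcup_{G'\in\mathcal C}\mathrm{Fix}(G').$$
By Step 1, each point of $\mathcal T_g$ is fixed by at most one member of $\mathcal C$.

Let $x\in\mathcal T_g$, with finite stabilizer $S_x\le\mathrm{Mod}_g$. Choose an $S_x$-invariant neighbourhood $\mathcal U$ of $x$ that is disjoint from its translates by elements outside $S_x$. Any member of $\mathcal C$ with a fixed point in $\mathcal U$ lies in $S_x$. So $\mathcal D\cap\mathcal U$ is either empty or equal to $\mathrm{Fix}(G')\cap\mathcal U$ for a unique $G'\in\mathcal C$, and this $G'$ is normal in $S_x$. Hence the image of $Z(\mathbb C)$ is a closed analytic subset of $\mathsf M_g(\mathbb C)$.

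By averaging, every $S_x$-invariant holomorphic germ on the submanifold $\mathrm{Fix}(G')$ at $x$ extends to an $S_x$-invariant germ on $\mathcal T_g$. The image, with its reduced structure, is therefore locally isomorphic to the quotient of a disc by a finite group. So it is smooth.

A holomorphic bijection between smooth curves is an isomorphism. By Steps 1 and 2, $Z(\mathbb C)\to\mathsf M_g(\mathbb C)$ is thus a closed analytic embedding. Being a closed immersion can be checked after base change to $\mathbb C$ and analytification, so the lemma follows. ∎

**Proof of Theorem C.** (1) Let the given cover correspond to the open subgroup $\Lambda\le\Pi$. By Lemma 10 and compactness, there is an open normal subgroup $\Omega_0$ of the profinite group $\mathrm{Out}(\widehat F)$ with $\mu^{-1}(\Omega_0)\le\Lambda$. Then $\Omega=\mu(\Lambda)\Omega_0$ is open, and $\mu^{-1}(\Omega)=\Lambda$.

The preimage of $\Omega$ in $\mathrm{Aut}(\widehat F)$ is open, so it is a congruence subgroup of $\mathrm{Aut}(\widehat F)$. By Corollary 3 it is the stabilizer of an open subgroup $M\le\widehat F$. This $M$ is normal, since its stabilizer contains the inner automorphisms. By residual finiteness and the last sentence of Corollary 3, we may arrange that the commutator of a basis of $F$ has order $e\ge42$ in $G=\widehat F/M$.

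The stabilizer of $M$ in $\Pi$ is exactly $\Lambda$. So the given cover is isomorphic to the connected component of $\mathcal H_G$ containing $M$. The ramification index on this component is $e$, and Lemma 11 applies.

(2) By Lemma 9 and part (1), there is a closed immersion of $\mathbb Q$-schemes $C^\circ\hookrightarrow\mathsf M_g$. Together with the structure map to $\operatorname{Spec}K$, it gives a closed immersion of $K$-schemes $C^\circ\hookrightarrow(\mathsf M_g)_K$.

The components of $C^\circ\times_{\mathbb Q}\mathbb C$ are indexed by the embeddings $K\to\mathbb C$, and they map onto pairwise disjoint Teichmüller curves. Hence an automorphism of $\mathbb C$ preserves the curve indexed by the inclusion $K\subset\mathbb C$ if and only if it fixes $K$ pointwise. The field of definition of that curve is therefore exactly $K$. ∎

## References

[As] M. Asada, *The faithfulness of the monodromy representations associated with certain families of algebraic curves*, J. Pure Appl. Algebra 159 (2001), 123–147.

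[Be] G. V. Belyi, *On Galois extensions of a maximal cyclotomic field*, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979), 267–276.

[BER] K.-U. Bux, M. Ershov and A. Rapinchuk, *The congruence subgroup property for Aut $F_2$: a group-theoretic proof of Asada's theorem*, Groups Geom. Dyn. 5 (2011), 327–353.

[BK] R. M. Bryant and L. G. Kovács, *Lie representations and groups of prime power order*, J. London Math. Soc. (2) 17 (1978), 415–421.

[C1] W. Y. Chen, *Moduli interpretations for noncongruence modular curves*, Math. Ann. 371 (2018), 41–126.

[C2] W. Y. Chen, *Nonabelian level structures, Nielsen equivalence, and Markoff triples*, Ann. of Math. 199 (2024); arXiv:2011.12940.

[C3] W. Y. Chen, *Noncongruence modular curves as Hurwitz spaces*, arXiv:2510.12003.

[DDH] S. Diaz, R. Donagi and D. Harbater, *Every curve is a Hurwitz space*, Duke Math. J. 59 (1989), 737–746.

[EM] J. S. Ellenberg and D. B. McReynolds, *Arithmetic Veech sublattices of SL(2,ℤ)*, Duke Math. J. 161 (2012), 415–429.

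[Fi] M. Finster, *Congruence Veech groups*, arXiv:1403.4860.

[GJ] E. Gutkin and C. Judge, *Affine mappings of translation surfaces: geometry and arithmetic*, Duke Math. J. 103 (2000), 191–213.

[He] F. Herrlich, *Teichmüller curves defined by characteristic origamis*, Contemp. Math. 397 (2006), 133–144.

[Hi] R. A. Hidalgo, *Automorphism groups of origami curves*, Arch. Math. 116 (2021).

[Mö] M. Möller, *Teichmüller curves, Galois actions and $\widehat{GT}$-relations*, Math. Nachr. 278 (2005); arXiv:math/0311308.

[S1] G. Schmithüsen, *An algorithm for finding the Veech group of an origami*, Experiment. Math. 13 (2004), 459–472.

[S2] G. Schmithüsen, *Veech groups of origamis*, PhD thesis, Karlsruhe, 2005.

[SW] J.-C. Schlage-Puchta and G. Weitze-Schmithüsen, *Totally non congruence Veech groups*, arXiv:1802.05024.

[Ve] W. A. Veech, *Teichmüller curves in moduli space, Eisenstein series and an application to triangular billiards*, Invent. Math. 97 (1989), 553–583.
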